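\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On the Absolute Continuity of $p$-Harmonic Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$ and $N\ge 2$. We prove that, in every bounded domain of $\R^N$, two operators of $p$-Laplace type whose difference satisfies a square Dini condition at the boundary have the same sets of harmonic measure zero. The condition is sharp up to an iterated logarithm. For $p\ne2$ we also prove that a diffeomorphism between the boundaries of two smooth domains preserves the sets of $p$-harmonic measure zero if and only if it is conformal.
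\end{abstract}

\keywords{$p$-laplacian, $p$-harmonic measure, square Dini condition, conformal maps}
\subjclass[2020]{31C45, 35J92, 35B20, 30C65}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a domain and let $E\subset\partial\Omega$. The harmonic measure of $E$ is the solution of the Dirichlet problem with boundary data $\chi_E$. This definition makes sense for every equation
$$
\operatorname{div}\A(x,\nabla u)=0
$$
of \emph{$p$-Laplace type}, $1<p<\infty$. By this we mean that $\A$ is measurable in $x$, continuous in $\xi$, and satisfies, for some $\Lambda\ge1$,
\begin{align}
&\A(x,\lambda\xi)=|\lambda|^{p-2}\lambda\,\A(x,\xi),\qquad |\A(x,\xi)|\le\Lambda|\xi|^{p-1},\label{A1}\\
&\big(\A(x,\xi+\zeta)-\A(x,\xi)\big)\cdot\zeta\ge\Lambda^{-1}(|\xi|+|\zeta|)^{p-2}|\zeta|^2 .\label{A2}
\end{align}
Following \cite[Ch.~11]{HKM}, the \emph{$\A$-harmonic measure} of an arbitrary set $E\subset\partial\Omega$ is
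$$
\omega_\A(E,x,\Omega)=\inf u(x).
$$
The infimum is over all \emph{upper functions} for $E$, that is, all $\A$-superharmonic $u\ge0$ whose lower limit is at least $1$ at every point of $E$. The model operator is $\A_p(\xi)=|\xi|^{p-2}\xi$, for which we write $\omega_p$. The function $\omega_\A(E,\cdot,\Omega)$ is $\A$-harmonic, so it is positive everywhere or zero everywhere. In the second case $E$ is called a \emph{null set}.

Martio \cite{M} singled out the determination of the null sets as the most interesting problem about $\omega_\A$, and noted that they depend on $\A$. In this paper we ask which changes of the operator and of the domain leave them unchanged.

\subsection{Previous Results}

For linear equations this is the classical problem of absolute continuity of elliptic measures. Caffarelli, Fabes and Kenig \cite{CFK} showed that continuity of the coefficients is not enough. Fabes, Jerison and Kenig \cite{FJK} identified the square Dini condition as the correct one in $C^1$ domains. The same condition had appeared in Carleson's work on quasiconformal maps \cite{C}. Dahlberg \cite{D} and Fefferman, Kenig and Pipher \cite{FKP} replaced it by Carleson measure conditions. Their theory now covers uniform domains with a capacity density condition \cite{AHMT} and related axiomatic settings \cite{FP}. It relies on the Green function and on the doubling property of elliptic measure.

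For $p\ne2$ there is no representation formula, and the null sets are very different. Building on Wolff's counterexample to the Fatou theorem \cite{W} (see \cite{L} for $p<2$), Llorente, Manfredi and Wu \cite{LMW} showed that the boundary of the half-plane is a finite union of null sets. The positive results concern special sets. Martio \cite{M} found a class of sets which are null for all operators. For a ball $B_\delta\subset\R^{N-1}$ of radius $\delta\le1$ centered at the origin, Llorente, Manfredi, Troy and Wu \cite{LMTW} proved
\begin{equation}\label{balls}
\omega_p(B_\delta,x,\R^N_+)\le C\Big(\frac{\delta}{|x|}\Big)^{\alpha(p,N)},\qquad
\omega_p(B_\delta,e_N,\R^N_+)\ge c\,\delta^{\alpha(p,N)} .
\end{equation}
The planar case is due to Lundstr\"om and Vasilis \cite{LV}, with
\begin{equation}\label{alpha}
\alpha(p,2)=\frac{2s-1+2\sqrt{s^2-s+1}}{3},\qquad s=\frac1{p-1}.
\end{equation}
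Spherical caps are treated in \cite{Ll}. We know of no earlier perturbation theorem for general null sets when $p\neq2$.

\subsection{Main Results}

Put $d(x)=\dist(x,\partial\Omega)$, and let $\ep:(0,\infty)\to[0,\infty)$ be nondecreasing. We compare two operators $\A$ and $\B$ such that, for a.e.\ $x$ and all $\xi$,
\begin{equation}\label{close}
|\B(x,\xi)-\gamma(x)\A(x,\xi)|\le\ep(d(x))\,|\xi|^{p-1},\qquad \int_0^1\ep(t)^2\,\frac{dt}t<\infty .
\end{equation}
Here $\gamma$ is locally Lipschitz, $\Lambda^{-1}\le\gamma\le\Lambda$ and $|\nabla\gamma|\le\Lambda$. The basic case is $\gamma=1$. Our first theorem requires no regularity of the domain, the operators or the set.

\begin{theo}\label{main}
Let $1<p<\infty$, let $\Omega\subset\R^N$, $N\ge2$, be a bounded domain, and let $\A,\B$ be operators of $p$-Laplace type satisfying \eqref{close}. For each $x_0\in\Omega$ and $0<\theta<1$ there is a constant $C$ such that
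$$
C^{-1}\omega_\A(E,x_0,\Omega)^{1/\theta}\le\omega_\B(E,x_0,\Omega)\le C\,\omega_\A(E,x_0,\Omega)^{\theta}
$$
for every $E\subset\partial\Omega$. In particular, $\omega_\A$ and $\omega_\B$ have the same null sets.
\end{theo}

The $p$-laplacian is conformally invariant only for $p=N$. Its null sets turn out to be conformally invariant for every $p$.

\begin{cor}\label{maps}
Let $\Omega,\Omega'$ be bounded domains and $\Phi:\overline\Omega\to\overline{\Omega'}$ a homeomorphism with $\Phi(\Omega)=\Omega'$. Then $\Phi$ and $\Phi^{-1}$ preserve the null sets of $\omega_p$ in each of the following cases.
\begin{enumerate}
\item $1<p<\infty$ and $\Phi$ is a M\"obius transformation.
\item $p=N$, $\Phi$ is quasiconformal in $\Omega$, and the ratio of the largest to the smallest singular value of $D\Phi(x)$ is a.e.\ at most $1+\ep(d(x))$, where $\int_0^1\ep(t)^2dt/t<\infty$.
\end{enumerate}
\end{cor}

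Our second theorem says that conformality is also necessary. It has no linear counterpart, since for $p=2$ every diffeomorphism of smooth boundaries preserves null sets. We call a map between hypersurfaces \emph{conformal} if its differential is everywhere a similarity.

\begin{theo}\label{rigid}
Let $\Omega,\Omega'\subset\R^N$ be bounded $C^2$ domains, $x_0\in\Omega$, $x_0'\in\Omega'$, and let $\phi:\partial\Omega\to\partial\Omega'$ be a $C^2$ diffeomorphism. Let $p,q\in(1,\infty)$ with $(p,q)\ne(2,2)$. The following are equivalent.
\begin{enumerate}
\item $p=q$ and $\phi$ is conformal.
\item For each $0<\theta<1$ there is $C$ such that, for all $E\subset\partial\Omega$,
$$
C^{-1}\omega_p(E,x_0,\Omega)^{1/\theta}\le\omega_q(\phi(E),x_0',\Omega')\le C\,\omega_p(E,x_0,\Omega)^\theta .
$$
\item $\phi$ maps every compact $\omega_p$-null set to an $\omega_q$-null set.
\end{enumerate}
\end{theo}

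Finally, the square in \eqref{close} is the correct power for every $p$.

\begin{theo}\label{sharp}
Let $1<p<\infty$, $N\ge2$ and $\Omega=\{(x',x_N):|x'|<4,\ 0<x_N<4\}$. Suppose that
\begin{equation}\label{div}
\int_0^{1/100}\frac{\ep(t)^2}{\log\log(1/t)}\,\frac{dt}t=\infty .
\end{equation}
Then there are an operator $\B(x,\xi)=|\xi|^{p-2}P(x)\xi$ of $p$-Laplace type, with $P$ smooth in $\Omega$ and $|P(x)-I|\le\ep(d(x))$, and a compact set $K\subset\partial\Omega$ which is null for $\omega_p$ but not for $\omega_\B$.
\end{theo}

\subsection{Remarks}
\begin{enumerate}
\item Perturbations of size $\ep(t)=(\log1/t)^{-\sigma}$ always preserve null sets if and only if $\sigma>1/2$. For general $\ep$ a gap of $\log\log(1/t)$ remains between Theorems \ref{main} and \ref{sharp}.

\item In arbitrary domains Theorem \ref{main} appears to be new even for linear equations. There it says that $d\omega_\B/d\omega_\A\in L^s(\omega_\A)$ for every $s<\infty$.

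\item By Theorem \ref{rigid}, for $p\ne2$ the null sets of a smooth domain determine both $p$ and the conformal structure of the boundary. For instance, if $N\ge3$ and $p\ne2$, a linear map of the ball preserves null sets only if it is a similarity. If $N=2$, every $\phi$ is conformal.

\item The Riesz measure of a positive $p$-harmonic function vanishing on the boundary is also called $p$-harmonic measure \cite{BL}. It is a different object and is not considered here.
\end{enumerate}

Section 2 contains the proof of Theorem \ref{main}. Section 3 studies the limit at infinity of periodic solutions in a half-space, and uses \eqref{balls} to find its symmetries. Theorems \ref{rigid} and \ref{sharp} are proved in sections 4 and 5.

We use without further reference the basic theory in \cite[Ch.~3, 6, 7, 9, 11]{HKM}: the Comparison Principle, Harnack's inequality, and the interior and boundary continuity estimates. Recall also that bounded superharmonic functions are supersolutions, and that harmonic measure is continuous along decreasing sequences of compact sets. We often omit the variable $x$ in $\A$ and $\B$.

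\section{Estimating harmonic measures with supersolutions of a different equation}

We combine two familiar devices: a concave change of the unknown, which makes a supersolution strict, and the level set method of De Giorgi and Stampacchia. Let $h$ be an $\A$-supersolution and $v$ a $\B$-solution. We show that an energy of $h$ on the set $\{v>e^th^\theta\}$ drops by a fixed factor whenever $t$ increases by about $\ep^2$. The energy at distance $2^{-j}$ from the boundary is at most of order $2^{jp}$. Hence, however large the total energy is at $t=0$, it is bounded once $t$ exceeds a multiple of $\sum_j\ep(2^{-j})^2$.

\subsection{The Comparison Estimate}

For use in section 4, we require $h$ to be a supersolution only near the boundary.

\begin{theo}\label{key}
Let $\Omega$ be a bounded domain, $x_0\in\Omega$, $0<\theta'<\theta<1$ and $a=\theta(p-1)$. Let $\B$ be of $p$-Laplace type in $\Omega$. Let $\A$ be of $p$-Laplace type in $D=\{x\in\Omega:d(x)<r_0\}$, and assume \eqref{close} in $D$. Fix a function $Q:(0,\infty)\to(0,\infty)$.

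Suppose that $0<\tau\le1$, that $h\in W^{1,p}_{\rm loc}(\Omega)$ is lower semicontinuous with $\tau\le h\le3$, that $h$ is an $\A$-supersolution in $D$, and that
\begin{equation}\label{Q}
\int_{\{d>r\}}h^a\big(1+|\nabla\log h|^p\big)\,dx\le Q(r)\,\tau^a\qquad\text{for all }r>0 .
\end{equation}
If $\liminf_{x\to z}h(x)>1$ for every $z\in E$, then $\omega_\B(E,x_0,\Omega)\le C\tau^{\theta'}$, where $C$ is independent of $h$, $\tau$ and $E$.
\end{theo}

\begin{proof}
\textbf{(Step I) Reduction to potentials.} Exhaust $\Omega$ by polyhedral open sets $\Omega_i\Subset\Omega$. Exhaust the open set $\{h>1\}$ by increasing finite unions of closed cubes $K_i\subset\Omega_i$. Let $v_i$ be the $\B$-potential of $K_i$ in $\Omega_i$. It is continuous, equals $1$ on $K_i$ and $0$ off $\Omega_i$, is $\B$-harmonic in $\Omega_i\setminus K_i$, and is $\B$-superharmonic in $\Omega_i$. The $v_i$ increase to a $\B$-superharmonic function $v_\infty$ which equals $1$ on $\{h>1\}$. Thus $v_\infty$ is an upper function for $E$.

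Fix $i$ and write $v=v_i$. No constant below depends on $i$. Put
$$
U=h^\theta,\qquad w=\log\frac vU,\qquad \xi=\nabla\log U,\qquad \zeta=\nabla w,\qquad d\nu=U^{p-1}dx=h^a\,dx .
$$
The set $\{v\ge U\}$ is a compact subset of $\Omega_i\setminus K_i$. Hence $w_+$ is a bounded $W^{1,p}$ function with compact support in $\Omega_i\setminus K_i$. For $t\ge0$ and $r>0$ define the finite quantities
$$
m(t)=\int_{\{w>t\}}|\xi|^p\,d\nu,\qquad J(r)=\int_{\{d>r\}}(1+|\xi|^p)\,d\nu .
$$

\smallskip\noindent\textbf{(Step II) Two inequalities.} We claim that for $t\ge0$, $0<s\le1$ and $0<r\le r_0/2$,
\begin{align}
\int_{\{w>t\}}|\nabla w|^p\,d\nu&\le C\,m(t),\label{grad}\\
m(t+s)&\le C_0\Big(\frac{\ep(r)^2}{s}\,m(t)+\nu(\{w>t\})+\frac{J(r)}s\Big).\label{level}
\end{align}
Let $\varphi=\min\{(w-t)_+,s\}$ and $S=\{t<w<t+s\}$. Test the equation for $v$ with $\int_t^{t+\varphi}e^{-(p-1)\sigma}d\sigma$. On $S$ we have $\B(\nabla v)=v^{p-1}\B(\xi+\zeta)$ and $ve^{-w}=U$, so
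\begin{equation}\label{veq}
\int_S\B(\xi+\zeta)\cdot\zeta\,d\nu=0 .
\end{equation}
This identity also holds for $s=\infty$. By \eqref{A1}, \eqref{A2} and Young's inequality the integrand is at least $c|\zeta|^p-C|\xi|^p$. This proves \eqref{grad}.

Let $\tilde\gamma$ be $\gamma$ times a Lipschitz cutoff function of $d$, with values in $[0,1]$, equal to $1$ for $d\le r_0/2$ and to $0$ for $d\ge3r_0/4$. Test the supersolution $h$ with $\theta^{p-1}h^{(\theta-1)(p-1)}\tilde\gamma\varphi$ and subtract \eqref{veq}. With $\kappa=(1-\theta)(p-1)/\theta>0$ we obtain
\begin{equation}\label{heq}
\kappa\int\tilde\gamma\varphi\,\A(\xi)\cdot\xi\,d\nu\le\int_S\big(\tilde\gamma\A(\xi)-\B(\xi+\zeta)\big)\cdot\zeta\,d\nu+\int\varphi\,\A(\xi)\cdot\nabla\tilde\gamma\,d\nu .
\end{equation}
We have $|\tilde\gamma\A(\xi)-\B(\xi)|\le\delta(x)|\xi|^{p-1}$, where $\delta\le C$ everywhere and $\delta\le\ep(r)$ on $\{d\le r\}$. By \eqref{A2}, the first integrand on the right of \eqref{heq} is at most
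\begin{equation}\label{square}
\delta|\xi|^{p-1}|\zeta|-\Lambda^{-1}(|\xi|+|\zeta|)^{p-2}|\zeta|^2\le C\delta^2|\xi|^p .
\end{equation}
To check \eqref{square}, assume $\xi\ne0$ and write $|\zeta|=y|\xi|$. The left side is positive only if $(1+y)^{p-2}y<\Lambda\delta$. Since $\delta$ is bounded, this forces $y\le C\delta$.

By Young's inequality the last term of \eqref{heq} is at most a small multiple of $\int\varphi|\xi|^pd\nu$ plus $C\int\varphi\,d\nu$. Since $\varphi\le1$, the left side of \eqref{heq} is at least $c\int\varphi|\xi|^pd\nu-cJ(r)$. Therefore
$$
s\,m(t+s)\le\int\varphi|\xi|^pd\nu\le C\big(\ep(r)^2m(t)+s\,\nu(\{w>t\})+J(r)\big),
$$
which is \eqref{level}.

\smallskip\noindent\textbf{(Step III) The square Dini condition.} Positive supersolutions satisfy the logarithmic Caccioppoli inequality $\int\eta^p|\nabla\log h|^p\le C\int|\nabla\eta|^p$. Take for $\eta$ a function of $d$ which equals $1$ on $[r,r_0/2]$ and is supported in $[r/2,3r_0/4]$. Using \eqref{Q} on $\{d>r_0/2\}$, we get $J(r)\le Cr^{-p}$ for $r\le r_0/2$. Also $\nu(\Omega)\le3^a|\Omega|$.

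Put $\lambda=2^{-p-2}$ and $s_j=C_0\ep(2^{-j})^2/\lambda+2^{-j}$. By \eqref{close}, $\sum s_j<\infty$. Fix $j_0$ so that $s_j\le1$ and $2^{-j}\le r_0/2$ for $j\ge j_0$, and let $T_0=\sum_{j\ge j_0}s_j$. Inequality \eqref{level} with $r=2^{-j}$ gives
$$
m(t+s_j)\le\lambda\,m(t)+C2^{j(p+1)}\qquad(t\ge0,\ j\ge j_0).
$$
Start from $t=0$ and apply this for $j=n,n-1,\dots,j_0$, in that order. Since $m$ is nonincreasing,
$$
m(T_0)\le\lambda^{n+1-j_0}m(0)+C\sum_{j\ge j_0}\lambda^{j-j_0}2^{j(p+1)} .
$$
The series converges. Letting $n\to\infty$ removes $m(0)$, and we conclude that
\begin{equation}\label{T0}
m(T_0)\le C .
\end{equation}

\smallskip\noindent\textbf{(Step IV) Decay to the level $\tau^a$.} The function $Z=U^{(p-1)/p}\varphi$ has compact support, and $\int|\nabla Z|^pdx\le Cm(t)$ by \eqref{grad}. The Sobolev inequality $\|Z\|_{pN/(N-1)}\le C\|\nabla Z\|_p$ and H\"older's inequality give
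$$
s^p\,\nu(\{w>t+s,\ d\le r\})\le\int_{\{d\le r\}}Z^pdx\le C\,|\{d\le r\}|^{1/N}m(t).
$$
Using this in \eqref{level}, with $t+s$ in place of $t$, we find
$$
m(t+2s)\le C\Big(\frac{\ep(r)^2}s+\frac{|\{d\le r\}|^{1/N}}{s^p}\Big)m(t)+\frac{C}{s}J(r).
$$
Fix $s\in(0,1]$ with $2sa\le\theta-\theta'$. The sets $\{x\in\Omega:d(x)\le r\}$ decrease to the empty set as $r\to0$. So we can fix $r$ for which the coefficient of $m(t)$ is at most $1/e$. Then \eqref{Q} and \eqref{T0} give
$$
m(T_0+2ns)\le Ce^{-n}+C\tau^a\qquad(n=0,1,\dots).
$$
Choose $n=\lceil a\log(1/\tau)\rceil$ and $T=T_0+2ns$. Then
\begin{equation}\label{T}
m(T)\le C\tau^a,\qquad e^T\le C\tau^{\theta'-\theta}.
\end{equation}

\smallskip\noindent\textbf{(Step V) Conclusion.} Since $d\nu\ge\tau^adx$, it follows from \eqref{grad} and \eqref{T} that $\int|\nabla(w-T)_+|^pdx\le C$. By Poincar\'e's inequality $\int(w-T)_+^pdx\le C$. By monotone convergence this remains true for $w_\infty=\log(v_\infty/U)$.

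On the ball $B_0=B(x_0,d(x_0)/4)$ we also have $\int_{B_0}(h/\tau)^adx\le C$. By Chebyshev's inequality there is a point $x_1\in B_0$ with $w_\infty(x_1)\le T+C$ and $h(x_1)\le C\tau$. Hence
$$
\omega_\B(E,x_1,\Omega)\le v_\infty(x_1)\le Ce^T\tau^\theta\le C\tau^{\theta'} .
$$
Harnack's inequality transfers the bound to $x_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

The hypothesis is symmetric in $\A$ and $\B$, up to constants, so it is enough to prove the upper bound. We may assume $\omega_\A(E,x_0,\Omega)<1$. Let $\omega_\A(E,x_0,\Omega)<\tau\le1$, and take an upper function $u\le1$ with $u(x_0)<\tau$. Put $h=2u+\tau$.

Since $0<a<p-1$, the weak Harnack inequality \cite[Ch.~3]{HKM}, applied along chains of balls, gives $\int_Fh^a\le C(F)h(x_0)^a\le C(F)(3\tau)^a$ for every compact $F\subset\Omega$. Testing with $h^{a-p+1}\eta^p$ gives
$$
\int\eta^ph^a|\nabla\log h|^p\le C\int h^a|\nabla\eta|^p .
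$$
Thus \eqref{Q} holds with $Q$ independent of $E$ and $\tau$. Theorem \ref{key} yields $\omega_\B(E,x_0,\Omega)\le C\tau^{\theta'}$, where $\theta'<1$ is arbitrary. Now let $\tau$ decrease to $\omega_\A(E,x_0,\Omega)$.\qed

\subsection{Proof of Corollary \ref{maps}}

Let $\Phi$ be bi-Lipschitz, or quasiconformal if $p=N$ (see \cite[Ch.~14]{HKM}). A bounded function $u$ is $p$-superharmonic if and only if $u\circ\Phi$ is superharmonic for
\begin{equation}\label{pull}
\A_\Phi(x,\xi)=|\det D\Phi|\,(G\xi\cdot\xi)^{(p-2)/2}G\xi,\qquad G=(D\Phi^TD\Phi)^{-1}.
\end{equation}
This operator is of $p$-Laplace type, and $\omega_p(\Phi(E),\Phi(x),\Omega')=\omega_{\A_\Phi}(E,x,\Omega)$. In case (1), $\A_\Phi=\|D\Phi\|^{N-p}\A_p$. In case (2), $|\A_\Phi-\A_N|\le C\ep(d)|\xi|^{N-1}$. Theorem \ref{main} applies in both cases.\qed

\section{Periodic $p$-harmonic functions in half spaces}

A periodic solution in $\R^N_+$ has a limit at infinity, which is a nonlinear mean of its boundary values. Wolff \cite{W} discovered that this mean can differ from the usual one. In homogenization it is known as the boundary layer limit; see for instance \cite{BM,FZ}. The goal of this section is to show that the mean determines both $p$ and the conformal structure of $\R^{N-1}$.

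\subsection{A Localization Lemma}

We write $B_R^+=B(0,R)\cap\R^N_+$.

\begin{lem}\label{local}
Let $\B(x,\xi)=|\xi|^{p-2}P(x)\xi$ be of $p$-Laplace type in $\R^N_+$, with $P=I$ for $x_N\ge2$. Let $u$ be $\B$-harmonic in $\R^N_+$, with $|u|\le L$ and $|\nabla u|\le Le^{-x_N/L}$. There are $C,\beta>0$, depending only on $N,p,\Lambda,L$, with the following property. Suppose that $R\ge C$, that $v\in C(\overline{B_R^+})$ is $\B$-harmonic in $B_R^+$ with $|v|\le L$, and that $v\le u$ where $x_N=0$. Then
$$
v(0,y)\le u(0,y)+CR^{-\beta}\qquad\text{for }1\le y\le R^\beta .
$$
\end{lem}

\begin{proof}
In the cone $\{x_N>-|x|/2\}$ there is a positive $p$-harmonic function $\varrho$, homogeneous of some degree $\sigma>0$ \cite{T}. Comparison with $x_N$ in $B_1^+$ shows that $\sigma\le1$. So on $\R^N_+$ the function $\varrho(x+e_N)$ has bounded gradient and is comparable to $(1+|x|)^\sigma$. Let $g=C_1R^{-\sigma}\varrho(x+e_N)$, with $C_1$ so large that $g>2L$ for $|x|=R$. Then $z=v-u-g$ is negative on $\partial B_R^+$.

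Put $X=\B(\nabla u+\nabla g)-\B(\nabla u)-\A_p(\nabla g)$. On bounded sets $\A_p$ is H\"older continuous with exponent $\kappa=\min\{1,p-1\}$. Hence $|X|\le C|\nabla g|^\kappa$ everywhere, and $|X|\le C|\nabla u|^\kappa$ for $x_N\ge2$. It follows that, for some $c_0\in(0,1)$,
$$
|X|\le C\eta\,\rho,\qquad\text{where }\eta=R^{-c_0},\quad\rho=e^{-c_0x_N}.
$$
Test the equations for $v$, $u$ and $g$ with $(z-t)_+$, where $t\ge0$. This gives
\begin{equation}\label{three}
\int_{\{z>t\}}\big(\B(\nabla v)-\B(\nabla u+\nabla g)+X\big)\cdot\nabla z\,dx=0 .
\end{equation}
Let $\ell=\max\{1,p-1\}$. Since $\nabla u+\nabla g$ is bounded, \eqref{A2} shows that for large $R$ the integrand is at least
$$
c|\nabla z|\min\{1,|\nabla z|\}^\ell-C\eta\rho|\nabla z|\ \ge\ \eta\rho\,\big(|\nabla z|-C'\eta^{1/\ell}\big).
$$
For the last inequality, consider separately the cases where $|\nabla z|$ is above and below a large multiple of $\eta^{1/\ell}$.

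Set $I(t)=\int\rho\,(z-t)_+dx$ and $\delta=\eta^{1/(2\ell)}$. Integrating by parts in $x_N$ and using \eqref{three}, we get for a.e.\ $t$
$$
I(t)\le C\int_{\{z>t\}}\rho|\nabla z|\le C\delta^2\int_{\{z>t\}}\rho=-C\delta^2I'(t).
$$
Therefore $I(\delta)\le CR^Ne^{-c/\delta}$.

Suppose that $z(0,y)>2\delta$ for some $1\le y\le\delta^{-1/2}$. By interior H\"older continuity, $z>3\delta/2$ on a ball of radius $c\delta^C$ about $(0,y)$. Then $I(\delta)\ge c\delta^C\exp(-\delta^{-1/2})$. As $\delta$ is a negative power of $R$, the two bounds are incompatible for large $R$. So $z(0,y)\le2\delta$ in this range, and it remains to note that $g(0,y)\le C(y/R)^\sigma$.
\end{proof}

\subsection{The Nonlinear Mean}

Taking $u$ constant and letting $R\to\infty$, after a translation and a dilation, we see that bounded $p$-harmonic functions in $\R^N_+$ obey the maximum principle.

Let $f$ be continuous on $\R^{N-1}$ and periodic with respect to some lattice. Perron's method gives a bounded periodic $p$-harmonic function $u_f\in C(\overline{\R^N_+})$ with boundary values $f$. By Harnack's inequality on the hyperplane $x_N=t+1$ and the maximum principle, the oscillation of $u_f$ over $\{x_N\ge t+1\}$ is at most a fixed fraction of its oscillation over $\{x_N\ge t\}$. So there is a number $M_p(f)$ such that
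\begin{equation}\label{exp}
|u_f(x)-M_p(f)|\le Ce^{-cx_N}\osc f .
\end{equation}
Here $c$ and $C$ depend only on $N$, $p$ and an upper bound for the diameter of a period cell.

\begin{lem}\label{stable}
{\bf (a)} If $v\in C(\overline{\R^N_+})$ is bounded and $p$-harmonic, and $v\le f$ on the boundary, then $v\le u_f$. In particular, $u_f$ is the only bounded solution with data $f$.

\smallskip\noindent
{\bf (b)} Let the domains $D_j$ converge to $\R^N_+$ locally in the $C^1$ sense. Let $v_j\in C(\overline{D_j})$ be uniformly bounded $p$-harmonic functions whose boundary values converge locally uniformly to $f$. Then $v_j\to u_f$ locally uniformly.
\end{lem}

\begin{proof}
{\bf (a)} If $f$ is smooth, then $\nabla u_f$ is bounded \cite{Li}, and it decays exponentially by \eqref{exp} and the interior gradient estimate. Move any given point to $e_N$ by a translation and a dilation, and let $R\to\infty$ in Lemma \ref{local}. For general $f$, compare both $v$ and $u_f$ with the solutions for smooth uniform approximations of $f$.

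{\bf (b)} By the interior and boundary continuity estimates, every subsequence has a further subsequence converging to a bounded $p$-harmonic function with boundary values $f$. Now apply (a).
\end{proof}

It follows that $M_p$ is monotone, and that $M_p(c_0+c_1f)=c_0+c_1M_p(f)$ for all real $c_0,c_1$. The mean is invariant under similarities of $\R^{N-1}$. It is not affected by adding variables on which $f$ does not depend. By (b) and \eqref{exp}, $M_p(f\circ L)$ depends continuously on the invertible linear map $L$.

\begin{lem}\label{bump}
Let $f_\delta:\R\to[0,1]$ be continuous and $1$-periodic, equal to $1$ on $\Z+[-\delta/2,\delta/2]$ and to $0$ outside $\Z+(-\delta,\delta)$. Then $c\,\delta^{\alpha(p,2)}\le M_p(f_\delta)\le C\delta^{\alpha(p,2)}$ for $0<\delta<1/4$.
\end{lem}

\begin{proof}
Write $u=u_{f_\delta}$ and $\alpha=\alpha(p,2)$. By \eqref{balls} and Harnack's inequality, $u\ge c\delta^\alpha$ on the line $x_2=1$. This gives the lower bound.

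Let $m(r)$ be the supremum of $u$ over the points at distance at least $r$ from $\Z\times\{0\}$. In $B^+_{1/2}$ the Comparison Principle gives $u\le m(1/2)+\omega_p(B_\delta,\cdot,\R^2_+)$. By \eqref{balls},
$$
m(1/4)\le m(1/2)+C\delta^\alpha .
$$
The function $m(1/4)-u$ is nonnegative at distance more than $1/4$ from $\Z\times\{0\}$, and it equals $m(1/4)$ on $(1/4,3/4)\times\{0\}$. Apply the boundary continuity estimate at $(1/2,0)$, then Harnack's inequality up to height $1$, and the maximum principle above that height. We find $m(1/4)-m(1/2)\ge c\,m(1/4)$. Hence $M_p(f_\delta)\le m(1/4)\le C\delta^\alpha$.
\end{proof}

\subsection{The Symmetries of the Mean}

An additional linear symmetry forces the mean to satisfy Fubini's theorem. As in Acz\'el's theorem on bisymmetric means \cite{A}, this in turn forces linearity.

\begin{theo}\label{mean}
Let $(p,q)\ne(2,2)$ and let $L$ be an invertible linear map of $\R^{N-1}$. If $M_p(f\circ L)=M_q(f)$ for all smooth periodic $f$, then $p=q$ and $L$ is a similarity.
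\end{theo}

\begin{proof}
The identity extends to continuous $f$. Taking $f$ to depend on one variable, we see that $M_p=M_q$ on such functions. By Lemma \ref{bump}, $\alpha(p,2)=\alpha(q,2)$. The expression \eqref{alpha} is strictly increasing in $s$, because $|2s-1|<2\sqrt{s^2-s+1}$. So $p=q\ne2$, and we write $M=M_p$.

Suppose that $L$ is not a similarity. Then $N\ge3$. By the singular value decomposition, $M$ is invariant under a diagonal map whose first two entries are $1$ and $\lambda>1$. It is also invariant under the integer powers of this map and under dilations. So for $F$ continuous and $\Z^2$-periodic, and $b=\lambda^n$,
\begin{equation}\label{stretch}
M\big(F(x_1,bx_2)\big)=M(F)=M\big(F(bx_1,x_2)\big).
\end{equation}
Let $u_b$ be the solution with data $F(x_1,bx_2)$, and let $\overline F(x_1)=M(F(x_1,\cdot))$. Blow up $u_b$ by the factor $b$ at arbitrary boundary points. Along a subsequence the data converge to $F(z_1,z_2+x_2)$ for some $z_1,z_2$. By Lemma \ref{stable}(b) and \eqref{exp}, for every $T>0$,
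$$
\limsup_{b\to\infty}\ \sup_{x'}\big|u_b(x',T/b)-\overline F(x_1)\big|\le Ce^{-cT}.
$$
The left side of \eqref{stretch} equals $M(u_b(\cdot,T/b))$, so it tends to $M(\overline F)$. The right side is treated in the same way. Thus the two iterated means agree:
$$
M_{x_1}M_{x_2}F=M_{x_2}M_{x_1}F .
$$

Take $F=g_0(x_2)+k(x_1)g_1(x_2)$, with $g_0,g_1,k$ continuous and $1$-periodic. Put $\psi(s)=M(g_0+sg_1)$. The last identity becomes
\begin{equation}\label{jensen}
M(\psi\circ k)=\psi(M(k)).
\end{equation}
We claim that the continuous function $\psi$ is affine. Suppose not. After changing the signs of $g_0$ and $g_1$ if necessary, there are an interval $[s_0,s_1]$ and an affine function $l\ge\psi$ on it, with equality at an interior point $s_*$ and strict inequality at both endpoints. Let
$$
k(x_1)=s_*+\min\{s_*-s_0,s_1-s_*\}\cos2\pi x_1 .
$$
By symmetry $M(k)=s_*$, so \eqref{jensen} gives $M(\psi\circ k)=M(l\circ k)$. But $\psi\circ k\le l\circ k$, and these functions are not identical. Two ordered $p$-harmonic functions in a plane domain which agree at one point are identical \cite[Theorem 2]{Ma}. Hence $u_{l\circ k}-u_{\psi\circ k}$ has a positive minimum on the line $x_2=1$ of the half-plane. This gives $M(\psi\circ k)<M(l\circ k)$, a contradiction.

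So $\psi$ is affine, and $M(g_0+g_1)+M(g_0-g_1)=2M(g_0)$. Therefore $M$ is a positive, translation invariant linear functional on $C(\R/\Z)$ with $M(1)=1$. It is thus the Lebesgue mean. Lemma \ref{bump} then gives $\alpha(p,2)=1$, that is, $p=2$. This contradiction completes the proof.
\end{proof}

\section{Conformal rigidity: Proof of Theorem \ref{rigid}}

Clearly (2) implies (3). We show that (1) implies (2) and that (3) implies (1). Let $n$ and $n'$ denote the inner unit normals of $\Omega$ and $\Omega'$.

\subsection{Proof of Theorem \ref{rigid} (Sufficiency)}

Assume (1), and let $\lambda=\|d\phi\|$, a positive $C^1$ function on $\partial\Omega$. Define
$$
\Phi(z+t\,n(z))=\phi(z)+t\lambda(z)\,n'(\phi(z)).
$$
For small $r_0$, $\Phi$ is a bi-Lipschitz $C^1$ map of $\{d<3r_0\}$ onto a one-sided neighborhood of $\partial\Omega'$. Its differential at $z+tn(z)$ is $\lambda(z)$ times an orthogonal map, up to an error $O(t)$. So $\A=\A_\Phi$, given by \eqref{pull}, and $\B=\A_p$ satisfy \eqref{close} near $\partial\Omega$, with $\gamma=\lambda(z)^{p-N}$ and $\ep(t)=Ct$.

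Let $\omega_p(\phi(E),x_0',\Omega')<\tau\le1$, and take an upper function $u\le1$ for $\phi(E)$ with $u(x_0')<\tau$. Let $\chi$ be a Lipschitz cutoff equal to $1$ for $d\le r_0$ and to $0$ for $d\ge2r_0$. Define $h$ in $\Omega$ by
$$
h^{a/p}=\chi\,\big((2u+\tau)\circ\Phi\big)^{a/p}+(1-\chi)\,\tau^{a/p}.
$$
Condition \eqref{Q} says that $(h/\tau)^{a/p}$ is bounded in $W^{1,p}_{\rm loc}(\Omega)$, uniformly in $E$ and $\tau$. The corresponding bound for $2u+\tau$ in $\Omega'$ was proved in section \ref{pfmain}. It is preserved by composition with $\Phi$ and by the cutoff. Theorem \ref{key} now gives $\omega_p(E,x_0,\Omega)\le C\tau^{\theta'}$. This proves the lower bound in (2). The upper bound follows by considering $\phi^{-1}$.\qed

\subsection{Proof of Theorem \ref{rigid} (Necessity)}

Assume that (1) fails. We construct a compact set violating (3) by a lacunary product, following the idea of \cite{W} and \cite{LMW}.

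Tangent spaces are Euclidean, so the means of section 3 are defined on them. By Theorem \ref{mean} there are $z_0\in\partial\Omega$ and a smooth periodic function $f$ on the tangent space $V$ of $\partial\Omega'$ at $\phi(z_0)$ with $M_p(f\circ d\phi_{z_0})\ne M_q(f)$. Let $\pi':\partial\Omega'\to V$ be the orthogonal projection and put $\pi=\pi'\circ\phi$. Replace $f$ by a suitable $c_0+c_1f$. By continuity there is then a neighborhood $O\subset\partial\Omega$ of $z_0$ on which $d\pi$ is invertible and
$$
M_p(f\circ d\pi_z)\le-1,\qquad M_q(f\circ d\pi'_{\phi(z)})\ge1 .
$$
Let $F=e^{\sigma f}$ with $\sigma>0$ small. Since $e^{\pm\sigma f}\le1\pm\sigma f+C\sigma^2$, there is $\mu\in(0,1)$ such that
\begin{equation}\label{mu}
M_p(F\circ d\pi_z)\le\mu,\qquad M_q\big((1/F)\circ d\pi'_{\phi(z)}\big)\le\mu\qquad(z\in O).
\end{equation}
For $g\in C(\partial\Omega)$, let $H(g)$ be the value at $x_0$ of the $p$-harmonic extension of $g$. Let $H'(g)$ be the value at $x_0'$ of the $q$-harmonic extension of $g\circ\phi^{-1}$.

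\begin{lem}\label{hom}
Let $g_0,g_1\in C(\partial\Omega)$, with $g_1\ge0$ compactly supported in $O$. Then
\begin{align*}
\limsup_{b\to\infty}H\big(g_0+g_1F(b\pi)\big)&\le H(g_0+\mu g_1),\\
\liminf_{b\to\infty}H'\big(g_0-g_1/F(b\pi)\big)&\ge H'(g_0-\mu g_1).
\end{align*}
\end{lem}

\begin{proof}
Let $v_b$ and $v$ be the $p$-harmonic extensions of $g_0+g_1F(b\pi)$ and $g_0+\mu g_1$. Let $b\to\infty$ and $z_b\to z$ in $\partial\Omega$. Along a subsequence, the boundary values of $x\mapsto v_b(z_b+x/b)$ converge to a translate of $g_0(z)+g_1(z)F\circ d\pi_z$. For $z\in\supp g_1$ the period cells have uniformly bounded diameter, and for other $z$ the limit is constant. By Lemma \ref{stable}(b), \eqref{exp} and \eqref{mu},
$$
\limsup_{b\to\infty}\ \sup_{z\in\partial\Omega}(v_b-v)\big(z+Tn(z)/b\big)\le Ce^{-cT}.
$$
Apply the Comparison Principle in $\{d>T/b\}$ and let $T\to\infty$. This gives the first inequality. The second follows in the same way, because $H'(-g)=-H'(g)$.
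\end{proof}

Let $0\le g\le1$ be continuous and compactly supported in $O$, and let $\eta>0$. We claim that there is a continuous $\tilde g$ with
\begin{equation}\label{step}
0\le\tilde g\le g,\qquad H'(\tilde g)>H'(g)-\eta,\qquad\omega_p(\supp\tilde g,x_0,\Omega)<\eta .
\end{equation}
Choose a continuous $0\le\chi\le1$, compactly supported in $O$ and equal to $1$ on $\supp g$. Choose $m$ with $\mu^m<\eta$. Put $\Pi_0=1$ and $\Pi_k=\Pi_{k-1}F(b_k\pi)$. The inequalities
$$
H(\mu^{m-k}\chi\Pi_k)<\eta,\qquad H'\big(g-\mu^{m-k}g/\Pi_k\big)>H'(g)-\eta
$$
hold for $k=0$. By Lemma \ref{hom} they hold successively for $k=1,\dots,m$, if each $b_k$ is chosen large enough. Let $\tilde g=g\,(1-1/\Pi_m)_+$. On its support $\chi\Pi_m\ge1$, and \eqref{step} follows.

Now start from some $g_0\not\equiv0$ of this kind, so that $H'(g_0)>0$. Obtain $g_j$ from $g_{j-1}$ by \eqref{step} with $\eta=2^{-j-1}H'(g_0)$. The compact sets $K_j=\supp g_j$ decrease, and
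$$
\omega_p(K_j,x_0,\Omega)\to0,\qquad\omega_q(\phi(K_j),x_0',\Omega')\ge H'(g_j)\ge H'(g_0)/2 .
$$
Hence $K=\bigcap K_j$ is $\omega_p$-null, while $\phi(K)$ is not $\omega_q$-null.\qed

\section{Singular perturbations: Proof of Theorem \ref{sharp}}

A perturbation of size $\eta$ in a single layer can shift the nonlinear mean by an amount of order $\eta$. We accumulate these shifts with Riesz products. Lemma \ref{local} allows the ratios of consecutive scales to grow only polynomially.

\smallskip\noindent\textbf{(Step I) One layer.} There is a $p$-harmonic function $W=e^{-\lambda x_N}f(x_1)$ with $\lambda>0$ and nowhere vanishing gradient, where $f$ is smooth and $1$-periodic and $|f|\le1$. It is due to Wolff \cite{W}; see \cite[Section 3]{SZ} for all $1<p<\infty$. Let $\psi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta\ge0$ put
$$
W_\eta=W+\eta\psi(x_N),\qquad P_\eta=I+\frac{\big(\A_p(\nabla W)-\A_p(\nabla W_\eta)\big)\otimes\nabla W_\eta}{|\nabla W_\eta|^p}.
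$$
Then $P_\eta$ is smooth, $|P_\eta-I|\le C\eta$, and $P_\eta=I$ outside $\{1\le x_N\le2\}$. Moreover,
$$
|\nabla W_\eta|^{p-2}P_\eta\nabla W_\eta=\A_p(\nabla W),
$$
so $W_\eta$ is harmonic for the operator $|\xi|^{p-2}P_\eta\xi$. This operator is of $p$-Laplace type, uniformly for small $\eta$, because $|\A_p(\xi+\zeta)-\A_p(\xi)|\le C(|\xi|+|\zeta|)^{p-2}|\zeta|$.

Lemma \ref{local} applies, with fixed $C$ and $\beta$, to all the functions $c_0+c_1W_\eta$ with $|c_0|,|c_1|\le4$, and to their horizontal and downward translates.

\smallskip\noindent\textbf{(Step II) The operator.} Fix an integer $m\ge2/\beta$. For $k\ge k_0$, where $k_0$ will be large, put
$$
R_k=k^m,\qquad b_k=(k!)^{m+4},\qquad y_k=\sum_{j\ge k}\frac j{b_j},\qquad\eta_k=c\min\{1,\ep(1/b_k)\},
$$
with $c>0$ small. On $[1/b_{k+1},1/b_k]$ we have $\log\log(1/t)\ge\log k$ and $\int dt/t=(m+4)\log(k+1)$. Hence \eqref{div} implies
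\begin{equation}\label{sum}
\sum_k\eta_k^2=\infty .
\end{equation}
Let $\chi(x')$ be a smooth cutoff equal to $1$ for $|x'|\le2$ and to $0$ for $|x'|\ge3$. Define $\B=|\xi|^{p-2}P\xi$ by
$$
P(x)=I+\chi(x')\sum_{k\ge k_0}\big(P_{\eta_k}(b_kx)-I\big).
$$
The $k$-th term is supported in the layer $1/b_k\le x_N\le2/b_k$, and $d(x)=x_N$ on its support. The layers are disjoint. So for small $c$ the operator $\B$ is of $p$-Laplace type and $|P-I|\le\ep(d)$.

\smallskip\noindent\textbf{(Step III) Passing through the layers.} Write $f_k(x')=f(b_kx_1)$.

\begin{lem}\label{layers}
Let $(\mathcal C,\iota)$ be either $(\A_p,0)$ or $(\B,1)$, and let $k_0\le l\le n$. Let $X_{l-1}$ be a positive constant, and let
$$
X_k=X_{k-1}+\alpha_k\,(f_k-\iota\eta_k)\qquad(l\le k\le n),
$$
where the $\alpha_k$ are functions of $x'$ with $|\alpha_k|\le X_{k-1}/4$. Assume that $\log X_k$ is $C_1b_k$-Lipschitz and that $\alpha_k/X_{k-1}$ is $C_1b_{k-1}$-Lipschitz.

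Let $1/2\le\rho\le2$. If $v\in C(\overline\Omega)$ is $\mathcal C$-harmonic, $0\le v\le1$, and $v(x',0)\le X_n(x')$ for $|x'|\le\rho$, then
$$
v(x',y_l)\le X_{l-1}+C/l\qquad\text{for }|x'|\le\rho-1/4 .
$$
Here $k_0$ is assumed large in terms of $N,p,C_1$, and $C$ depends only on $N,p,C_1$.
\end{lem}

\begin{proof}
Put $\alpha_k=0$ and $X_k=X_n$ for $k>n$. Let $\rho_k=\rho-\sum_{j\ge k}R_j/b_j\ge\rho-1/4$ and
$$
\delta_k=\sup_{|x'|\le\rho_k}\big(v(x',y_k)-X_{k-1}(x')\big)_+\le1 .
$$
By continuity $\delta_k\to0$. It is therefore enough to prove $\delta_k\le\delta_{k+1}+Ck^{-2}$ for $k\ge l$.

Fix $z\in\R^{N-1}$ with $|z|\le\rho_k$. Since $v\le1$, we may assume $X_{k-1}(z)\le1$. Consider the upper half ball of radius $R_k/b_k$ centered at $(z,y_{k+1})$. It lies in $\{|x'|\le\rho_{k+1}\}$ and meets only the $k$-th layer. We have $b_{k-1}R_k/b_k=k^{-4}$ and $b_ky_{k+1}\le k^{-2}$. By the Lipschitz bounds, on the flat part of its boundary
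$$
v(x)\le X_k(x')+\delta_{k+1}\le X_{k-1}(z)+\alpha_k(z)\big(W_{\iota\eta_k}(b_kx)-\iota\eta_k\big)+\delta_{k+1}+Ck^{-2}.
$$
The right side is $\mathcal C$-harmonic in the half ball. Rescale by $b_k$ and apply Lemma \ref{local} with $R=R_k$ and $y=k\le R_k^\beta$. The resulting point is $(z,y_k)$, and there $W_{\iota\eta_k}(b_kx)-\iota\eta_k=O(e^{-\lambda k})$. Since $R_k^{-\beta}\le k^{-2}$, we get $v(z,y_k)\le X_{k-1}(z)+\delta_{k+1}+Ck^{-2}$.
\end{proof}

\noindent\textbf{(Step IV) The compact set.} Put $a_k=\eta_k/4$. Then
$$
(1+a_kf_k)\big(1-a_k(f_k-\eta_k)\big)\ge1+a_k\eta_k-2a_k^2=1+\eta_k^2/8 .
$$
By \eqref{sum} we can split $\{k\ge k_0\}$ into consecutive finite blocks $I_1,I_2,\dots$ so long that the products
$$
Y_j=\prod_{k\in I_j}(1+a_kf_k),\qquad Z_j=\prod_{k\in I_j}\big(1-a_k(f_k-\eta_k)\big)
$$
satisfy $Y_jZ_j\ge16^j$. Define
$$
K_i=\{(x',0):|x'|\le1,\ Z_j(x')\le4^j\text{ for }1\le j\le i\},\qquad K=\bigcap_iK_i .
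$$
Let $Y_{j,k}$ and $Z_{j,k}$ be the same products restricted to indices at most $k$. Their logarithms are $Cb_k$-Lipschitz, since $\sum_{j\le k}b_j\le2b_k$. This gives the Lipschitz bounds in the two applications of Lemma \ref{layers} below, with a constant $C_1$ depending only on $f$.

We first show that $K$ is $\omega_p$-null. Fix a continuous cutoff $\chi_1$ on $\partial\Omega$, equal to $1$ on $\{|x'|\le1,\ x_N=0\}$ and supported in $\{|x'|\le3/2,\ x_N=0\}$. Let $v_j$ be the $p$-harmonic extension of $\chi_1\min\{1,4^{-j}Y_j\}$. On $K$ we have $Y_j\ge4^j$, so $v_j$ is an upper function for $K$. Apply Lemma \ref{layers} with $X_k=4^{-j}Y_{j,k}$, $l=l_j=\min I_j$ and $\rho=2$. It gives
$$
v_j(x',y_{l_j})\le4^{-j}+C/l_j\qquad(|x'|\le7/4).
$$
On the rest of the level $x_N=y_{l_j}$, the function $v_j$ is at most the $p$-harmonic extension of $\chi_1$, which tends to $0$ there uniformly as $j\to\infty$. By the maximum principle above this level, $v_j\to0$ in $\Omega$. So $K$ is $\omega_p$-null.

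Next we show that $K$ is not $\omega_\B$-null. Fix $i$ and put $X=\sum_{j\le i}4^{-j}Z_j$. Let $\chi_2$ be a continuous cutoff on $\partial\Omega$, equal to $1$ on $\{|x'|\le1/2,\ x_N=0\}$ and supported in $\{|x'|\le1,\ x_N=0\}$. The function $\chi_2(1-X)_+$ is at most $1$ and vanishes off $K_i$. Hence its $\B$-harmonic extension $u$ satisfies $u\le\omega_\B(K_i,\cdot,\Omega)$. Apply Lemma \ref{layers} to $v=1-u$, with $X_k=\sum_{j\le i}4^{-j}Z_{j,k}$, $l=k_0$ and $\rho=1/2$. Since $X_{k_0-1}\le1/3$,
$$
\omega_\B\big(K_i,(0,y_{k_0}),\Omega\big)\ge\frac23-\frac C{k_0}\ge\frac12
$$
if $k_0$ was chosen large enough. Letting $i\to\infty$ gives the same bound for $K$.\qed

\end{document}
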